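\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Chat{\hat{\mathbb C}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\mi{\mu_{\mathrm{in}}}
\def\mo{\mu_{\mathrm{out}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Rotation domains and unbounded distortion]{Rotation domains of arbitrary holomorphic maps and unbounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Siegel disks and Herman rings that are compactly contained in the domain of an arbitrary holomorphic map. For almost every rotation number, each boundary component is shown to be a Jordan curve through a critical point, on which the map is bi-H\"older conjugate to the rotation. The proof rests on distortion estimates for Dirichlet energies.
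\end{abstract}

\maketitle

\section{Introduction}

Let $f:\cD\to\C$ be a holomorphic function on a domain $\cD\subset\C$. Let $\theta\in(0,1)$ be irrational, with continued fraction $[0;a_1,a_2,\dots]$ and convergents $p_n/q_n$.

\begin{defin}[Rotation domain]
A domain $\Delta\subset\cD$ is a \emph{rotation domain} of $f$ with rotation number $\theta$ if there is a conformal isomorphism $\varphi$ from $\D$, or from an annulus $\{\rho<|z|<1\}$ with $\rho>0$, onto $\Delta$ such that
\[
f(\varphi(z))=\varphi(e^{2\pi i\theta}z),
\]
and no larger subdomain of $\cD$ has this property. It is called a \emph{Siegel disk} in the first case and a \emph{Herman ring} in the second. It is \emph{relatively compact} if $\overline\Delta$ is a compact subset of $\cD$.
\end{defin}

Two questions about $\partial\Delta$ go back to the early 1980s, see \cite{Do,He}. Herman asked whether it contains a critical point when $\theta$ is Diophantine. Douady and Sullivan asked whether it consists of Jordan curves. Both were raised with rational maps in mind, and both make sense for every relatively compact rotation domain, for instance for every bounded Siegel disk of an entire function. In this generality the second question also needs an arithmetic condition: Ch\'eritat \cite{Ch} constructed a relatively compact Siegel disk bounded by a pseudo-circle. The best published result for arbitrary $f$ that we know of is due to Graczyk and \'Swi\k atek \cite{GS}. It gives a critical point on the boundary of a relatively compact Siegel disk when the $a_n$ are bounded. Such rotation numbers form a set of measure zero.

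We answer both questions, for arbitrary $f$, for almost every $\theta$. The arithmetic conditions that we use are
\begin{align}
\log a_n&=O(n\log n),\label{Eq:Slow}\\
\log q_n&=O(n).\label{Eq:Typical}
\end{align}
Almost every $\theta$ satisfies \eqref{Eq:Typical}, see \cite{Kh}. Since $a_n\le q_n$ and $q_{n+2}\ge2q_n$, condition \eqref{Eq:Typical} implies \eqref{Eq:Slow} and also implies that $\theta$ is Diophantine.

Our estimates resemble those of parabolic surgery. Ha\"issinsky \cite{Ha} converts an attracting basin into a parabolic one by a map whose dilatation is comparable to $m$ on the $m$-th fundamental quadrilateral. David's theorem \cite{Da} tolerates this growth. Mamayusupov \cite[Section~3]{Ma} showed for Newton maps that the required estimate survives pulling back along orbits that hit critical points, because such an orbit meets only boundedly many of them. Both features have analogues at the boundary of a rotation domain, where a large $a_n$ plays the part of a nearly parabolic point. A map known only near $\overline\Delta$ has no global model over which to spread a Beltrami coefficient, so we perform no surgery. We measure distortion instead by the Dirichlet energy of bump functions on invariant curves. This energy can be pulled back at the price of boundedly many critical passages. At the $n$-th scale it is bounded by a weighted average of $\log(1+a_{k})$, $k>n$, and growth of order $n$, or even $n\log n$, is harmless. The result is as follows.

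\begin{mainthm}[Boundaries of rotation domains]\label{Thm:Main}
Let $\Delta$ be a relatively compact rotation domain of a holomorphic function $f$, with rotation number $\theta$ satisfying \eqref{Eq:Slow}. Then
\begin{enumerate}[(a)]
\item $\varphi$ extends to a homeomorphism between the closures; in particular, every component of $\partial\Delta$ is a Jordan curve;
\item if $\theta$ is Diophantine, then every component of $\partial\Delta$ contains a critical point of $f$;
\item if $\theta$ satisfies \eqref{Eq:Typical}, then the boundary values of $\varphi$ and their inverse are H\"older continuous, and every component of $\partial\Delta$ has Hausdorff dimension less than $2$ and is conformally removable.
\end{enumerate}
All three conclusions therefore hold for almost every $\theta$.
\end{mainthm}

Applying the theorem to an iterate gives the following statement, in which nothing is assumed about the order of growth or the singular values.

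\begin{cor}
For almost every $\theta$ and every entire function $g$, each bounded periodic Siegel disk of $g$ with rotation number $\theta$ is a H\"older Jordan domain, and the boundary of some disk in its cycle contains a critical point of $g$. If $g$ has no critical points, then all its Siegel disks with rotation number $\theta$ are unbounded.
\end{cor}

\begin{xrem}
The theorem also applies to rational maps of degree at least $2$, after moving a point outside $\overline\Delta$ to $\infty$. Some condition is needed in (c) even for quadratic polynomials \cite{BC}. We do not treat all Diophantine numbers: those that violate \eqref{Eq:Slow} are not covered.
\end{xrem}

Earlier results on unbounded type concern special families. Petersen and Zakeri \cite{PZ} adapted Ha\"issinsky's surgery to prove (a) and (b) for quadratic polynomials under the condition $\log a_n=O(\sqrt n)$. Zhang extended this to all polynomials \cite{Zh2} and to the sine family \cite{Zh3}. Renormalization reaches further for polynomials, see Shishikura--Yang \cite{SY}, Dudko--Lyubich \cite{DL} and Dudko--Luo--Zhang \cite{DLZ}. For bounded type, Siegel disks are known to be quasidisks for all rational maps \cite{Zh1} and for certain entire functions \cite{Za,YZZ}. Ghys \cite{Gh} and Herman \cite{He} found a critical point on the boundary under topological assumptions, and \cite{CR,BF} treat certain maps with two singular values. We know of no earlier proof of (c) for almost every $\theta$, even for quadratic polynomials.

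Several ingredients below have predecessors. Working on invariant curves inside $\Delta$ is Shishikura's idea, see \cite{Zh1}. Starting from a shortest interval and spreading an estimate around the circle is the method of Herman and \'Swi\k atek \cite{Sw}. Bounding the degeneration at one scale by a fraction of the degeneration at finer scales is the scheme of \cite{DL}, where it rests on the Covering Lemma of Kahn and Lyubich \cite{KL}. Here it rests on an elementary inequality for quadratic forms, Lemma~\ref{Lem:Step}.

\emph{Overview of the paper.} Section~\ref{Sec:Curves} defines the energy on an invariant curve and relates it to Euclidean geometry. Section~\ref{Sec:Transport} follows the energy along orbits and proves the a priori bound, Proposition~\ref{Thm:Bound}. Section~\ref{Sec:Proof} deduces Main Theorem~\ref{Thm:Main}.

\emph{Notations.} We write $\T=\mathbb R/\mathbb Z$, $R(t)=t+\theta$, and $I(t,a)=[t-a,t+a]\subset\T$. The Dirichlet integral of a function $U$ on $\Chat$ is $D(U)=\int|\nabla U|^2\,dA$. The letters $C$ and $c$ denote positive constants that may depend on $f$, $\varphi$ and $\theta$, but on no other quantity. In particular they do not depend on the radius $r$ introduced below.

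\section{Geometric properties of invariant curves}\label{Sec:Curves}

From now on $f$, $\Delta$ and $\varphi$ are as in Main Theorem~\ref{Thm:Main}. We study the boundary component that corresponds to $|z|=1$. The other component of a Herman ring is handled by replacing $\varphi(z)$ with $\varphi(\rho/z)$. This changes $\theta$ to $1-\theta$ and preserves all the hypotheses. For a Siegel disk we put $\rho=1/2$.

We begin with two preparatory lemmas. The first is standard.

\begin{lem}\label{Lem:Rotation}
Let $j$ run through $q_n$ consecutive integers. Then every point of $\T$ is within $2/q_n$ of one of the points $j\theta$, and an arc of length $100/q_n$ contains at most $103$ of them.
\end{lem}

\begin{proof}
After a translation, $0\le j<q_n$. Then $|j\theta-jp_n/q_n|<1/q_n$, and the points $jp_n/q_n$ are distinct and equally spaced in $\T$.
\end{proof}

The second lemma supplies a finite set of singular values. Factorizations of this kind are known, see \cite{RY}; we include a proof.

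\begin{lem}\label{Lem:Factor}
There are a neighborhood $\mathcal N$ of $\overline\Delta$, a univalent map $\iota:\mathcal N\to\C$ and a rational function $P$ such that $f=P\circ\iota$ on $\mathcal N$.
\end{lem}

\begin{proof}
Choose open sets $\overline\Delta\subset\mathcal N\Subset\mathcal N_1\Subset\mathcal N_2\Subset\cD$. Let $p$ be a polynomial whose zeros are those of $f'$ in $\overline{\mathcal N_2}$, with the same multiplicities. Let $H$ be a polynomial such that $(f-H)/p^2$ is holomorphic near $\overline{\mathcal N_2}$. By Runge's theorem this quotient is uniformly approximated on $\overline{\mathcal N_2}$ by rational functions $S$. Then
\[
P:=H+p^2S=f+e\,(f')^2,
\]
where $e$ is holomorphic in $\mathcal N_2$ and as small as we wish.

Write $P(z+h)=P(z)+P'(z)h+h^2Q(z,h)$. For $z\in\mathcal N_1$ and small $h$, the function $Q$ is bounded uniformly in the approximation. The equation $P(z+f'(z)\xi)=f(z)$ follows from
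\[
e+(1+2ef''+e'f')\,\xi+\xi^2Q(z,f'\xi)=0 .
\]
If $e$ is small, Rouch\'e's theorem gives a unique small solution $\xi(z)$, which is holomorphic in $\mathcal N_1$. The map $\iota=\mathrm{id}+f'\xi$ is close to the identity on $\mathcal N_1$, hence injective on $\mathcal N$.
\end{proof}

Let $d$ be the degree of $P$ and $V$ the finite set of its critical values. Fix $r_0\in(\rho,1)$ so close to $1$ that $\varphi(\{r_0\le|z|<1\})$ avoids $V$. For $r_0<r<1$ put
\[
\gamma(t)=\gamma_r(t)=\varphi(re^{2\pi it}),\qquad \Gamma=\gamma(\T).
\]
Then $\Gamma$ is an analytic Jordan curve, and $f\circ\gamma=\gamma\circ R$. The \emph{inner side} of $\Gamma$ is the component of $\Chat\setminus\Gamma$ that contains $\varphi(\{\rho<|z|<r\})$. The other component is the \emph{outer side}. For $z\notin\Gamma$, let $\omega_z$ be the harmonic measure of $\Gamma$ seen from $z$, regarded as a probability measure on $\T$.

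\begin{defin}[Energy]
Let $u:\T\to\mathbb R$ be Lipschitz. Its \emph{harmonic extension} is the continuous function $U$ on $\Chat$ that is harmonic off $\Gamma$ and satisfies $U\circ\gamma=u$. The \emph{energy} of $u$ is $\cE(u)=2\pi D(U)$.
\end{defin}

By Dirichlet's principle, $U$ minimizes $D$ among continuous extensions of class $W^{1,2}$. We write $\cE(u,w)$ for the associated bilinear form.

Map one side of $\Gamma$ conformally onto $\D$, and pull the measure $|dz||dw|/|z-w|^2$ on $\partial\D\times\partial\D$ back to $\T\times\T$. This defines measures $\mi$ and $\mo$, one for each side. With $\mu=\mi+\mo$, Douglas' formula reads
\begin{equation}\label{Eq:Douglas}
\cE(u)=\iint|u(s)-u(t)|^2\,d\mu(s,t).
\end{equation}
Suppose that four consecutive arcs $I_1,\dots,I_4$ tile $\T$, and that $I_k$ corresponds to the arc of $\partial\D$ between $z_k$ and $z_{k+1}$. For $m=\mi$ or $m=\mo$, integration and Ptolemy's identity give
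\begin{equation}\label{Eq:Cross}
m(I_1\times I_3)=\log\frac{|z_1-z_3||z_2-z_4|}{|z_2-z_3||z_1-z_4|},
\qquad
e^{-m(I_1\times I_3)}+e^{-m(I_2\times I_4)}=1 .
\end{equation}
The same identities hold for $d\mu_0=\pi^2\,ds\,dt/\sin^2\pi(s-t)$, which comes from the parametrization $e^{2\pi it}$.

\begin{lem}\label{Lem:Inner}
We have $c\,\mu_0\le\mi\le C\mu_0$.
\end{lem}

\begin{proof}
Let $\phi$ map the inner side conformally onto $\D$. By reflection, $g(z)=\phi(\varphi(rz))$ extends to a univalent map of the fixed annulus $\{\rho/r_0<|z|<r_0/\rho\}$. The density of $\mi$ with respect to $\mu_0$ is
\[
\frac{|g'(z)g'(w)|\,|z-w|^2}{|g(z)-g(w)|^2},\qquad |z|=|w|=1 .
\]
It is positive, continuous, and unchanged when $g$ is post-composed with a M\"obius map. Univalent maps of a fixed annulus form a compact family modulo such post-composition.
\end{proof}

We have no such bound for $\mo$. At each scale, however, there is a place where it is controlled.

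\begin{lem}\label{Lem:Good}
For every $0<a\le1/8$ there is $t^*\in\T$ such that
\[
\mu\big(I(t^*,a)\times(\T\setminus I(t^*,3a))\big)\le C,\qquad
\mo\big(I(t^*-2a,a)\times I(t^*+2a,a)\big)\ge\tfrac14 .
\]
\end{lem}

\begin{proof}
Map the outer side conformally onto $\D$, and choose $t^*$ so that the image of $I_1=I(t^*,a)$ is as short as possible. Let $I_2$ and $I_4$ be the two adjacent arcs of length $2a$, and let $I_3$ be the rest of $\T$. The images of $I_2$ and $I_4$ are at least as long as that of $I_1$ and do not overlap it, so their chords are at least $|z_1-z_2|$. Hence $|z_1-z_3|\le2|z_2-z_3|$ and $|z_2-z_4|\le2|z_1-z_4|$. By \eqref{Eq:Cross}, $\mo(I_1\times I_3)\le\log4$ and $\mo(I_2\times I_4)\ge\log(4/3)>1/4$. The same argument gives $\mu_0(I_1\times I_3)\le\log4$, and Lemma~\ref{Lem:Inner} completes the proof.
\end{proof}

\begin{defin}[Bumps and capacity]
Let $0<a<b\le1/8$. A \emph{bump} for $(t;a,b)$ is a Lipschitz function $u:\T\to[0,1]$ that equals $1$ on $I(t,a)$ and vanishes outside $I(t,b)$. The \emph{capacity} $\capa(t;a,b)$ is the infimum of the energies of such bumps.
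\end{defin}

\begin{lem}\label{Lem:Diam}
\begin{enumerate}[(a)]
\item We have $\diam\Gamma\ge c$. If $\capa(t;a,b)\le L$, then
\[
\dist\big(\gamma(I(t,a)),\gamma(\T\setminus I(t,b))\big)\ge c\,e^{-L}\diam\gamma(I(t,a)).
\]
\item If $1/8\ge b_0>\dots>b_k>0$ and $\capa(t;b_{i+1},b_i)\le L$ for $0\le i<k$, then
\[
\diam\gamma(I(t,b_k))\le Ce^{L}k^{-1/2}\diam\gamma(I(t,b_0)).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Some Laurent coefficient $c_k$ of $\varphi$ with $k\ne0$ is nonzero. Since $c_kr^k$ is a Fourier coefficient of $\gamma$, we get $\diam\Gamma\ge c$.

Let $E=\gamma(I(t,a))$, and let $F$ be the closure of $\gamma(\T\setminus I(t,b))$. Fix $j\ge1$ such that $j\theta$ is within $1/8$ of $1/2$ in $\T$. Then the arcs $F$ and $f^{\circ j}(F)$ cover $\Gamma$. The map $f^{\circ j}$ is Lipschitz on $\overline\Delta$, so $\diam F\ge c$. As $\Delta$ is bounded,
\[
\ell:=\min(\diam E,\diam F)\ge c\diam E .
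\]
Let $\delta=\dist(E,F)$; we may assume $\delta<\ell/2$. Consider the circles centered at a point of $E$ nearest to $F$, with radii between $\delta$ and $\ell/2$. Each of them meets both $E$ and $F$. Integrating over them and using the Cauchy--Schwarz inequality, we find that every bump has energy at least $\log(\ell/2\delta)$. Thus $\delta\ge\ell e^{-L}/2$.

(b) By (a), the $k+1$ points $\gamma(t+b_i)$ are at mutual distance at least $ce^{-L}\diam\gamma(I(t,b_k))$. They all lie in $\gamma(I(t,b_0))$. The claim follows by comparing areas.
\end{proof}

\section{Transport of energy through critical points}\label{Sec:Transport}

Composition with $P$ multiplies Dirichlet integrals by $d$, so a naive pullback along an orbit loses this factor at every step. The next lemma shows that the factor is paid only when the support is seen with large harmonic measure from a critical value. It also shows that, in a sum of two functions, only the offending summand pays.

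\begin{lem}[One step]\label{Lem:Step}
There is a measure $\nu$ on $\T$, depending on $r$ but with $\nu(\T)\le C$, that has the following property. Let $u,w\ge0$ be Lipschitz functions on $\T$. Assume that $u\equiv0$, or that $u$ is supported in a closed arc $T\ne\T$ with $\nu(T)\le1$. Then
\[
\cE\big((u+w)\circ R\big)\le\cE(u+w)+(d-1)\,\cE(w)+\|u+w\|_\infty\int(u+w)\,d\nu .
\]
\end{lem}

\begin{proof}
Fix a smooth function $0\le\chi\le1$ with compact support in $\mathcal N$ that equals $1$ near $\overline\Delta$. Define
\[
\sigma=2\pi f_*\big(|\nabla^2\chi|\,dA\big)+2000\sum_{v\in V}\delta_v,
\qquad
\nu=\int\omega_z\,d\sigma(z),
\]
where $\nabla^2$ is the Laplacian. The measure $\sigma$ is finite, does not depend on $r$, and gives no mass to $\Gamma$. Let $U$ and $W$ be the harmonic extensions of $u$ and $w$. Since $U(z)+W(z)=\int(u+w)\,d\omega_z$, we have
\begin{equation}\label{Eq:Sigma}
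\int(U+W)^2\,d\sigma\le\|u+w\|_\infty\int(u+w)\,d\nu .
\end{equation}
If $u\equiv0$, skip the next two steps and take $\Psi=W\circ P$ in the last one.

\textbf{Removing the critical values.} Map each side of $\Gamma$ conformally onto the upper half-plane so that $\gamma(T)$ becomes $[0,+\infty]$. Let $v\in V$, and work in the coordinate of the side containing $v$. Then $\varepsilon:=\omega_v(T)\le1/2000$ and $v=|v|e^{i\pi(1-\varepsilon)}$. So $v$ lies in the closed half-disk $H_v$ with center $-|v|$ and radius $\pi\varepsilon|v|$. Let $2H_v$ be the concentric half-disk of twice the radius. For $z\in2H_v$ and $x\ge0$ we have
\[
\operatorname{Im}z\le\pi\operatorname{Im}v,\qquad |z-x|\ge\tfrac23(|v|+x)\ge\tfrac23|v-x| .
\]
Comparing Poisson kernels gives $U\le8U(v)$ on $2H_v$.

Let $\eta_v$ equal $1$ on $H_v$, vanish outside $2H_v$, and be linear in the radius in between. Then $\int|\nabla\eta_v|^2=3\pi/2$. Put $\eta=\max_v\eta_v$ and $U'=(1-\eta)U$. The functions $\eta U$ and $\eta^2U$ vanish on $\Gamma$, so they are orthogonal in the Dirichlet inner product to $U$ and to $W$. Consequently
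\[
D(\eta U)=\int\nabla U\cdot\nabla(\eta^2U)+\int U^2|\nabla\eta|^2\le96\pi\sum_{v\in V}U(v)^2
\]
and
\begin{equation}\label{Eq:Cut}
2\pi D(U'+W)=2\pi D(U+W)+2\pi D(\eta U)\le\cE(u+w)+2000\sum_{v\in V}U(v)^2 .
\end{equation}

\textbf{Lifting by $P$.} Let $T^\circ$ be the interior of $T$. The union of $\Gamma\setminus\gamma(T^\circ)$ and the half-disks $H_v$ is a continuum that contains $V$, and $U'$ vanishes on it. Its complement $G$ is connected, because the half-disks are centered on the real axis. Thus $G$ is a simply connected domain without critical values of $P$, and $G\cap\Gamma=\gamma(T^\circ)$. There is a branch $\psi$ of $P^{-1}$ on $G$ with
\[
\psi(\gamma(t))=\iota(\gamma(t-\theta))\qquad\text{for }t\in T^\circ .
\]
Let $\widetilde U=U'\circ P$ on $\psi(G)$, and $\widetilde U=0$ elsewhere. Since $U'\circ P$ vanishes on the boundary of $\psi(G)$, this function is continuous and of class $W^{1,2}$. Put $\Psi=\widetilde U+W\circ P$.

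The point $\iota(\gamma(s))$ belongs to $\psi(G)$ exactly when $s+\theta\in T^\circ$. Hence $\Psi\circ\iota\circ\gamma=(u+w)\circ R$. Also $0\le\Psi\le(U+W)\circ P$. Integrating separately over $\psi(G)$ and over its complement, we obtain
\begin{align}
D(\Psi)&=\int_G|\nabla(U'+W)|^2+d\,D(W)-\int_G|\nabla W|^2\nonumber\\
&=D(U'+W)+(d-1)D(W).\label{Eq:Lift}
\end{align}

\textbf{Returning to the dynamical plane.} Put $\Theta=\Psi\circ\iota$. The function $\chi\Theta$, extended by zero, is an extension of $(u+w)\circ R$ to $\Chat$. Integration by parts and the injectivity of $\iota$ give
\[
D(\chi\Theta)=\int\chi^2|\nabla\Theta|^2-\int\Theta^2\chi\,\nabla^2\chi
\le D(\Psi)+\int\big((U+W)\circ f\big)^2|\nabla^2\chi| .
\]
The lemma follows from Dirichlet's principle together with \eqref{Eq:Sigma}, \eqref{Eq:Cut} and \eqref{Eq:Lift}.
\end{proof}

Call an arc $T$ \emph{singular} if $\nu(T)>1$, and \emph{regular} otherwise. Fix $n_0$ with $q_{n_0}\ge400$, and put $\Lambda=206\,\nu(\T)$. Let $n\ge n_0$, let $T$ be an arc of length at most $100/q_n$, and let $j$ run through at most $2q_n$ consecutive integers. By Lemma~\ref{Lem:Rotation},
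\begin{equation}\label{Eq:Passages}
\sum_j\nu(T+j\theta)\le\Lambda .
\end{equation}
In particular, at most $\Lambda$ of the arcs $T+j\theta$ are singular. This is the bound on the number of critical passages.

\begin{lem}\label{Lem:Spread}
Let $n\ge n_0$, and let $u:\T\to[0,1]$ be a Lipschitz function supported in an arc $T$ of length at most $100/q_n$. Then $\cE(u\circ R^{\circ j})\le C(1+\cE(u))$ for $0\le j\le q_n$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{Lem:Step} to $u\circ R^{\circ i}$. Use it as the first function if $T-i\theta$ is regular, and as the second function otherwise, with the other function zero. This step adds at most $\nu(T-i\theta)$ to the energy, after multiplying it by $d$ in the singular case. By \eqref{Eq:Passages}, the final energy is at most $d^\Lambda(\cE(u)+\Lambda)$.
\end{proof}

\begin{defin}[Distortion at level $n$]
For $n\ge n_0$ we put
\[
K_n=1+\sup_{t\in\T}\capa(t;11/q_n,50/q_n).
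\]
\end{defin}

For fixed $r$ the sequence $K_n$ is bounded. Indeed, $\Gamma$ is analytic, so $\mu$ is at most a multiple of $\mu_0$, and piecewise linear bumps of a fixed shape have bounded energy with respect to $\mu_0$. Our task is to find a bound that does not depend on $r$.

The next proposition says that different levels behave like resistors in series. This is not automatic, because a single narrow gap in $\Gamma$ could contribute to the capacity at all levels at once.

\begin{prop}[Series law]\label{Thm:Series}
Let $n_0\le n_1<\dots<n_N$ with $n_{i+1}\ge n_i+12$. Then for every $t\in\T$,
\[
\capa(t;11/q_{n_N},50/q_{n_1})\le C+C\Big(\sum_{i=1}^N\frac1{K_{n_i}}\Big)^{-1},
\]
where $C$ does not depend on $N$.
\end{prop}

\begin{proof}
Put $Q_i=q_{n_i}$ and $T_i=I(t,50/Q_i)$. Note that $Q_{i+1}\ge64Q_i$. We shall take a convex combination of $N$ bumps. Each of them is chosen at its own moment along the orbit of $t$, at which it interacts weakly with all the finer ones.

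\textbf{Choice of the bumps.} Let $t_i^*$ be given by Lemma~\ref{Lem:Good} for $a=3/Q_i$. By Lemma~\ref{Lem:Rotation} there is an integer $J_i$ with $Q_i\le J_i<2Q_i$ such that $t_i=t+J_i\theta$ is within $2/Q_i$ of $t_i^*$. Then $J_1<\dots<J_N$. Since $I(t_i,1/Q_i)\subset I(t_i^*,3/Q_i)$ and $I(t_i^*,9/Q_i)\subset I(t_i,11/Q_i)$, we have
\begin{equation}\label{Eq:Separate}
\mu\big(I(t_i,1/Q_i)\times(\T\setminus I(t_i,11/Q_i))\big)\le C .
\end{equation}
Let $u_i$ be a bump for $(t_i;11/Q_i,50/Q_i)$ with $\cE(u_i)\le K_{n_i}$. Call the index $i$ \emph{active at time $j$} if $0\le j\le J_i$, and in that case put
\[
u_i^j=u_i\circ R^{\circ(J_i-j)} .
\]
This is a bump for $(t+j\theta;11/Q_i,50/Q_i)$, and it is supported in $T_i+j\theta$.

Let $l>i$ and $j=J_i$. Then $u_l^j$ is supported in $I(t_i,1/Q_i)$. In the bilinear version of \eqref{Eq:Douglas} for $u_i^j$ and $u_l^j$, the integrand is at most $1$. It vanishes unless one variable is in $I(t_i,1/Q_i)$ and the other is outside $I(t_i,11/Q_i)$. So \eqref{Eq:Separate} gives
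\begin{equation}\label{Eq:Crossterm}
\cE(u_i^j,u_l^j)\le C_0\qquad(l>i,\ j=J_i),
\end{equation}
where $C_0$ is twice the constant in \eqref{Eq:Separate}.

\textbf{Pulling back.} By downward induction on $j$, starting at $j=J_N$, we define numbers $M^j_{il}\ge0$ for the active indices such that
\begin{equation}\label{Eq:Matrix}
\cE\Big(\sum_ix_iu_i^j\Big)\le\sum_{i,l}M^j_{il}\,x_ix_l\qquad\text{whenever all }x_i\ge0 .
\end{equation}
When the index $i$ becomes active, at $j=J_i$, we adjoin the entries $M^j_{ii}=K_{n_i}$ and $M^j_{il}=M^j_{li}=C_0$ for $l>i$. By \eqref{Eq:Crossterm} this preserves \eqref{Eq:Matrix}.

To pass from $j$ to $j-1$, call an active index $i$ singular or regular according to the type of $T_i+j\theta$. Let $u$ and $w$ be the sums of the terms $x_iu_i^j$ over the regular and the singular indices, respectively. The arcs are nested, so $u$ is zero or is supported in a regular arc. Thus Lemma~\ref{Lem:Step} applies. We bound both $\cE(u+w)$ and $\cE(w)$ by \eqref{Eq:Matrix}, and we bound the last term in that lemma by $\sum_{i,l}\nu(T_i+j\theta)x_ix_l$. It follows that \eqref{Eq:Matrix} holds at time $j-1$ with
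\[
M^{j-1}_{il}=\nu(T_i+j\theta)+
\begin{cases}
d\,M^j_{il}&\text{if $i$ and $l$ are both singular},\\
M^j_{il}&\text{otherwise}.
\end{cases}
\]
The entry with indices $i,l$ is updated only at times $1\le j\le J_i<2Q_i$. By \eqref{Eq:Passages}, it is multiplied by $d$ at most $\Lambda$ times, and the terms added to it sum to at most $\Lambda$. Therefore
\[
M^0_{ii}\le d^\Lambda(K_{n_i}+\Lambda),\qquad M^0_{il}\le d^\Lambda(C_0+\Lambda)\quad(i\ne l).
\]
If $\sum x_i=1$, then $\sum x_iu_i^0$ is a bump for $(t;11/Q_N,50/Q_1)$, and its energy is at most $C+C\sum K_{n_i}x_i^2$. It remains to take $x_i$ proportional to $1/K_{n_i}$.
\end{proof}

We now use the series law to bound the distortion itself.

\begin{prop}[A priori bound]\label{Thm:Bound}
There is $\kappa\in(0,1)$, independent of $r$, such that for all $n\ge n_0$,
\[
K_n\le CB_n,\qquad\text{where}\quad B_n=\sum_{k\ge1}\kappa^k\log(1+a_{n+k}).
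\]
\end{prop}

\begin{proof}
Let $N\ge1$ be an integer to be fixed later; the constants below do not depend on it. Put $m=n+12N$ and $K^*=\max_{1\le i\le N}K_{n+12i}$.

\textbf{A bump at the good place.} Let $t^*$ be given by Lemma~\ref{Lem:Good} for $a=13/q_n$. Divide each of the arcs $I(t^*\pm2a,a)$ into $k=\lceil2q_m/q_n\rceil$ equal pieces. These have length at most $13/q_m$. By Lemma~\ref{Lem:Good} we can choose one piece from each arc, say $J$ and $J'$, such that $\mo(J\times J')\ge1/(4k^2)$. By Lemma~\ref{Lem:Inner} we also have $\mi(J\times J')\ge c/k^2$.

Let $X$ and $Y$ be the two components of $\T\setminus(J\cup J')$, with $t^*\in X$. Apply the second identity in \eqref{Eq:Cross} to each side of $\Gamma$. Since $1-e^{-x}\ge x/(1+x)$ for $x\ge0$, we get
\begin{equation}\label{Eq:XY}
\mu(X\times Y)\le C\log k\le C\log(q_m/q_n).
\end{equation}

Next apply Proposition~\ref{Thm:Series}, with $n_i=n+12i$, at the midpoints of $J$ and $J'$. It gives bumps $b$ and $b'$ that equal $1$ on $J$ and $J'$ respectively, are supported within $50/q_{n+12}<1/q_n$ of these midpoints, and have energy at most $C+CK^*/N$. Define
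\[
u=\max(\mathbf 1_X,b,b').
\]
This is a bump for $(t^*;13/q_n,40/q_n)$. It equals $1$ outside $Y$, and it equals $\max(b,b')$ outside $X$. So, unless one of the points $s,t$ is in $X$ and the other is in $Y$,
\[
|u(s)-u(t)|^2\le|b(s)-b(t)|^2+|b'(s)-b'(t)|^2 .
\]
By \eqref{Eq:Douglas} and \eqref{Eq:XY},
\[
\cE(u)\le\cE(b)+\cE(b')+2\mu(X\times Y)\le C\log(q_m/q_n)+CK^*/N .
\]

\textbf{Spreading around the circle.} Given $t\in\T$, choose $0\le j<q_n$ such that $t+j\theta$ is within $2/q_n$ of $t^*$. Then $u\circ R^{\circ j}$ is a bump for $(t;11/q_n,50/q_n)$. By Lemma~\ref{Lem:Spread},
\[
K_n\le C_1\log(q_m/q_n)+C_1K^*/N
\]
with a constant $C_1$ independent of $r$, $n$ and $N$.

Now fix $N\ge2C_1$ and define $\kappa$ by $\kappa^{12N}=3/4$. The numbers $B_n$ are finite by \eqref{Eq:Slow}, and they are bounded below by a positive constant. Since $q_{i}\le(1+a_i)q_{i-1}$, we have $\log(q_m/q_n)\le\frac43B_n$. Moreover, $B_{n+i}\le\kappa^{-i}B_n\le\frac43B_n$ for $1\le i\le12N$. For fixed $r$ the number $S=\sup_{n\ge n_0}K_n/B_n$ is finite, and we have shown that
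\[
S\le\tfrac43C_1+\tfrac23S .
\]
Hence $S\le4C_1$.
\end{proof}

\section{Proof of Main Theorem~\ref{Thm:Main}}\label{Sec:Proof}

All estimates of the previous sections are uniform in $r$. We now let $r$ tend to $1$.

\begin{proof}[Proof of Main Theorem~\ref{Thm:Main}]
\textbf{(a)} By \eqref{Eq:Slow} and Proposition~\ref{Thm:Bound}, $K_n\le Cn\log n$. The series $\sum1/(n\log n)$ diverges along every arithmetic progression. So Proposition~\ref{Thm:Series} provides a constant $L$ with the following property: for every $0<b\le1/8$ there is $a\in(0,b)$ such that $\capa(t;a,b)\le L$ for all $t$ and all $r$.

Iterating, we obtain a decreasing sequence $b_i$, independent of $t$ and $r$, with $\capa(t;b_{i+1},b_i)\le L$. By Lemma~\ref{Lem:Diam}(b),
\[
\diam\gamma_r(I(t,b_k))\le Ck^{-1/2}.
\]
Thus the bounded family $(\gamma_r)$ is equicontinuous. Choose $r_k\to1$ such that $\gamma_{r_k}$ converges uniformly to a map $\gamma_1$. By the maximum principle, the functions $\varphi(r_kz)$ converge uniformly on $\{r_0\le|z|\le1\}$. Hence $\varphi$ extends continuously to the unit circle, with boundary values $\gamma_1$, and $f\circ\gamma_1=\gamma_1\circ R$.

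By Lemma~\ref{Lem:Diam}(a), $\gamma_1$ is not constant. It is not constant on any arc either, since finitely many forward translates of the interior of an arc cover $\T$. Passing to the limit in the same lemma, and using Proposition~\ref{Thm:Bound}, we get
\begin{equation}\label{Eq:Lower}
|\gamma_1(s)-\gamma_1(t)|\ge c\,e^{-CB_n}\diam\gamma_1(I(t,11/q_n))>0
\end{equation}
whenever $n\ge n_0$ and $s\notin I(t,50/q_n)$. So $\gamma_1$ is injective, and $\Gamma_1=\gamma_1(\T)$ is a Jordan curve in $\partial\Delta$. For a Herman ring the same holds for the other boundary circle. The two curves are disjoint, because they lie in different components of $\Chat\setminus\Delta$. This proves (a).

\textbf{(b)} We follow Ghys \cite{Gh}. We use the theorem of Herman and Yoccoz \cite{Yo}: an orientation preserving real-analytic circle diffeomorphism with Diophantine rotation number is real-analytically conjugate to the rotation.

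Suppose that $\Gamma_1$ contains no critical point. By (a), $f$ is injective on $\Gamma_1$, and hence on a neighborhood of $\Gamma_1$. It preserves the side of $\Gamma_1$ on which $\Delta$ lies, so near $\Gamma_1$ it preserves the other side as well. Map that other side conformally onto $\D$. By Carath\'eodory's theorem and reflection, $f$ becomes a real-analytic circle diffeomorphism with rotation number $\pm\theta$. Its linearization provides a thin invariant collar of $\Gamma_1$ on that side, on which $f$ is a bijection.

The union of $\Delta$, $\Gamma_1$ and this collar is a larger disk or annulus in $\cD$. The map $f$ is a conformal automorphism of it that preserves the curves $\gamma_r(\T)$, so $f$ is conjugate there to the rotation. This contradicts the maximality of $\Delta$.

\textbf{(c)} Assume \eqref{Eq:Typical}. Since $q_n\ge a_1\cdots a_n$, we have $\sum_{k\le n}\log(1+a_k)\le Cn$, and therefore
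\[
B_n\le Cn,\qquad\sum_{n\le m}B_n\le Cm .
\]
Hence there is a constant $L'$ such that, for all large $m$, at least half of the levels $n\in[n_0,m]$ satisfy $K_n\le L'$ for every $r$. Let $n_1<n_2<\cdots$ consist of every twelfth such level, so that $n_i\le Ci$. Put $b_i=50/q_{n_i}$. Then $b_{i+1}<11/q_{n_i}$, and so $\capa(t;b_{i+1},b_i)\le L'$.

By Lemma~\ref{Lem:Diam}(b) there is a fixed $k$ such that $\diam\gamma_r(I(t,b_i))$ is at least halved whenever $i$ increases by $k$. Thus
\[
\diam\gamma_1(I(t,b_i))\le Ce^{-ci},
\]
while $b_{i+1}\ge e^{-Ci}$ by \eqref{Eq:Typical}. It follows that $\gamma_1$ is H\"older continuous.

For the inverse, let $s$ and $t$ be at a small distance $\delta$ in $\T$, and let $n$ be the least integer with $50/q_n<\delta$. Then $n\le C\log(1/\delta)$. By Beurling's projection theorem \cite{GM}, an arc of $\Gamma_1$ of diameter $x$ has harmonic measure at most $C\sqrt x$ in $\Delta$, seen from a fixed point. This harmonic measure is comparable to the length of the corresponding arc of $\T$. Hence $\diam\gamma_1(I(t,11/q_n))\ge c/q_n^2$, and \eqref{Eq:Lower} gives
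\[
|\gamma_1(s)-\gamma_1(t)|\ge c\,e^{-Cn}\ge c\,\delta^{C}.
\]

Finally, let $\Omega$ be the component of $\Chat\setminus\Gamma_1$ that contains $\Delta$. Near the unit circle, its Riemann map differs from $\varphi$ by a map that extends conformally across the circle. So the Riemann map has H\"older boundary values. By the theorem of Hardy and Littlewood, applied after a M\"obius change of coordinate if $\infty\in\Omega$, it is H\"older continuous on $\overline\D$. The boundary of a simply connected domain with a H\"older continuous Riemann map has Hausdorff dimension less than $2$ \cite{JM} and is conformally removable \cite{JS}. This proves (c).
\end{proof}

\end{document}
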